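\documentclass[11pt,reqno]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\operatorname{E}}
\newcommand{\Prob}{\operatorname{P}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\TV}{\mathrm{d}_{\mathrm{TV}}}
\newcommand{\GOE}{\mathrm{GOE}}
\newcommand{\Wi}{\mathrm{W}}
\newcommand{\Gs}{\mathsf{G}}
\newcommand{\Ss}{\mathsf{S}}
\newcommand{\To}{\rightsquigarrow}

\title{The middle-scale equivalence of Wishart and Gaussian matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A $p$-dimensional Wishart matrix with $n$ degrees of freedom stops being close to a Gaussian matrix when $p$ reaches $n^{1/3}$. We show that for statistical inference it remains Gaussian as long as $p/n\to0$. A normal sample with an unknown covariance matrix $\Sigma$, near the identity in operator norm, and an observation of $\Sigma$ in GOE noise can each be converted into the other. The conversions take polynomial time, have vanishing total variation error, and lose $O((p+\log n)^{1/3}n^{2/3})$ observations. This order is optimal when $n^{2/5}\ll p\ll n$, and a pilot sample of the same order removes the restriction on $\Sigma$. In particular, the spiked covariance and spiked Wigner models are statistically and computationally equivalent in every middle-scale regime, for every prior. The proof shows that each of the two ensembles is an approximate convolution factor of the other, with an explicit log-concave remainder.
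\end{abstract}

\section{Introduction}\label{sec:intro}

Two distributions on the real symmetric matrices have been at the center of random matrix theory since its early days. The Wishart distribution $\Wi_p(n,\Sigma)$ is the law of $nS$, where $S$ is the sample covariance matrix of $n$ independent $\mathrm N_p(0,\Sigma)$ vectors. The Gaussian orthogonal ensemble $\GOE(p)$ has density proportional to $\exp(-\tr G^2/4)$. For $\Sigma=I$ and fixed $p$, the central limit theorem gives $\sqrt n(S-I)\Rightarrow\GOE(p)$. Much of classical multivariate analysis accordingly treats $S$ as if it were $\Sigma$ plus Gaussian noise.

Jiang and Li \cite{JL} and Bubeck, Ding, Eldan and R\'acz \cite{BDER} proved that this approximation holds in total variation while $p^3/n\to0$. It fails from that point on \cite{BDER,RR}; see \cite{Meyer} for a recent non-asymptotic bound. Ch\'etelat and Wells \cite{CW} went on to study all the \emph{middle-scale} regimes, in which $p\to\infty$ and $p/n\to0$. For each $K$ they found a density that approximates the Wishart distribution when $p^{K+3}/n^{K+1}\to0$, and they interpreted the scales $p\asymp n^{(K+1)/(K+3)}$ as an infinite sequence of phase transitions.

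Their motivation was statistical. Practice follows what they call the binary view: classical theory when $p/n$ is small, and high-dimensional theory otherwise. Their results show that this view is too coarse for the distribution of $S$. Is it also too coarse for inference about $\Sigma$? Could a test, an estimator or an efficient algorithm achieve something with a normal sample that it could not achieve in Gaussian noise, or the reverse?

This is a question about families of distributions, and we pose it in Le Cam's terms. Write
\[
\Ss_n(\Sigma)=\mathrm N_p(0,\Sigma)^{\otimes\lfloor n\rfloor},
\qquad
\Gs_n(A)=\text{the law of }A+G/\sqrt n,\quad G\sim\GOE(p).
\]
One family is \emph{converted} into another by a randomized map, or Markov kernel, that does not know the parameter. The error is the total variation distance between the output and its target. Our main result is the following.

\begin{theorem}\label{thm:main}
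There are absolute constants $C,c>0$ with the following property. If $C(p/n)^{1/3}\le\eta\le c$, then each of the experiments
\[
\Ss_n(\Sigma),\qquad \Gs_n(\Sigma),\qquad \Gs_n(\Sigma^{-1})
\]
can be converted in polynomial time into each of the others, with $n$ replaced by $(1-C\eta)n$. The error is at most $n^Ce^{-c\eta^3n}$, simultaneously for all $\Sigma$ with operator norm $\|\Sigma-I\|\le\eta$.
\end{theorem}

Whenever $p/n\to0$, we can let $\eta\to0$ in such a way that the error vanishes. Then, for every bounded loss, any risk attainable in one experiment is asymptotically attainable in the others with $o(n)$ more observations. The same holds for the risk attainable in polynomial time. In this sense the binary view is correct for inference. The statement includes the regimes with $\log p/\log n\to1$, which lie beyond all the approximations of \cite{CW}.

No rank or sparsity condition is imposed on $\Sigma-I$. The parameter set is also much larger than a contiguous neighborhood, since it contains pairs at Kullback--Leibler divergence of order $np\eta^2\ge p^2$. In fact, a pilot sample of size $\eta n$ brings any covariance matrix into this set, so the theorem has a version valid for all positive-definite $\Sigma$ (Corollary \ref{cor:global}).

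For $p\ge\log n$, the theorem loses $O(p^{1/3}n^{2/3})$ observations. Our second result shows that this cannot be improved.

\begin{theorem}\label{thm:lower}
There is an absolute constant $c>0$ with the following property. Let $n\to\infty$ with $p^5/n^2\to\infty$ and $p\le cn$, and let $0\le\eta\le c(p/n)^{1/3}$. Then for any Markov kernels $K_n$, efficient or not,
\[
\sup_{\|\Sigma-I\|\le3\sqrt{p/n}}\TV\big(K_n\Gs_{(1+\eta)n}(\Sigma),\,\Ss_n(\Sigma)\big)\to1.
\]
The same is true with $\Gs_{(1+\eta)n}(\Sigma^{-1})$ in place of $\Gs_{(1+\eta)n}(\Sigma)$.
\end{theorem}

The closest earlier work comes from average-case complexity, where the condition $p^3\ll n$ has been a recurring obstacle. Following \cite{BR,GMZ}, Brennan and Bresler \cite{BB19} reduced the planted clique problem to sparse principal component analysis, and one of their reductions uses the Wishart--GOE approximation directly. In \cite{BB20} they produced a negative spike by inverting a Wishart matrix, again under the cubic condition. Bresler and Harbuzova \cite{BH} gave a reduction from the spiked covariance model to the spiked Wigner model, built for a sparse spike of rank one. Theorem \ref{thm:main} gives reductions in both directions for every prior, with an asymptotically lossless correspondence of signal strengths (Section \ref{sec:spiked}). We also convert samples from $\mathrm N(0,\Sigma)$ into samples from $\mathrm N(0,\Sigma^{-1})$ for well-conditioned $\Sigma$, as soon as $n$ is a large multiple of $p$ (Corollary \ref{cor:invert}). In statistics, Gaussian equivalence is known for structured covariance models such as stationary time series \cite{GNZ}. We know of no earlier equivalence for unstructured $\Sigma$ beyond the cubic range. Measuring the difference between experiments in additional observations goes back to Le Cam \cite{LC}.

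Our approach starts from a classical fact: one natural exponential family can be converted into another when the second is a convolution factor of the first \cite{EM}. By Cram\'er's theorem a Gaussian law has only Gaussian factors, so this seems to be of no use here. However, Bercovici and Voiculescu \cite{BV} showed that Cram\'er's theorem fails in free probability. We prove a total variation counterpart of that failure for matrices. Up to a small error, a GOE matrix is a Wishart matrix plus an independent remainder, and a Wishart matrix is a GOE matrix plus an independent remainder. Approximate deconvolutions of scalar laws appear in the reverse heat flow of \cite{EPRSY} and in the signed kernels of \cite{LBP}. Our remainders come from truncating the integral in the known duality between characteristic polynomials of orthogonal and symplectic ensembles \cite{BrH,Des}. The truncation makes them positive and log-concave, and log-concavity makes the conversions efficient.

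Section \ref{sec:hermite} introduces the truncated integral, and Section \ref{sec:remainder} proves the two factorizations. We derive the conversions for the precision matrix in Section \ref{sec:precision} and for the covariance matrix in Section \ref{sec:covariance}, where Theorem \ref{thm:main} is proved. Section \ref{sec:spiked} treats spiked models and Section \ref{sec:cost} proves Theorem \ref{thm:lower}. Standard tools are collected in Section \ref{sec:aux}, and open questions in Section \ref{sec:conclusion}.

\section{Notation and definitions}\label{sec:notation}

The operator and Frobenius norms are $\|\cdot\|$ and $\|\cdot\|_F$, and $\preceq$ is the positive semidefinite order. A scalar in a matrix expression stands for that multiple of the identity. Total variation distance takes values in $[0,1]$. The letters $C,c$ denote positive absolute constants that may change from line to line.

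We use two standard bounds \cite{DS}. If $X$ is a $p\times m$ standard normal matrix with $m\ge p$, its singular values lie within $\sqrt p+t$ of $\sqrt m$ with probability at least $1-2e^{-t^2/2}$. If $G\sim\GOE(p)$, then $\Prob(\|G\|>2\sqrt p+t)\le2e^{-t^2/4}$.

On symmetric matrices, let $\partial_{ab}=\frac{1+\delta_{ab}}2\,\partial/\partial M_{ab}$. Then $\nabla f=(\partial_{ab}f)$ is the gradient for the Frobenius inner product. For matrix-valued $F$, put $(\nabla\cdot F)_{ab}=\sum_c\partial_{ac}F_{cb}$, so that $\nabla\cdot(fF)=(\nabla f)F+f\,\nabla\cdot F$. For $r=(M-x)^{-1}$,
\begin{equation}\label{eq:resolvent}
\nabla\log\det(M-x)=r,\qquad \nabla\cdot r=-\tfrac12(r^2+r\tr r).
\end{equation}
Integration by parts gives
\begin{equation}\label{eq:ibp}
\E[GF(G)]=2\E[\nabla\cdot F(G)],
\qquad
\int XX^t\,(\nabla\cdot F)(XX^t)\,dX=-\frac m2\int F(XX^t)\,dX.
\end{equation}
In the first identity $F$ and its derivatives have polynomial growth. In the second they decay rapidly, and $X$ ranges over $\R^{p\times m}$. To obtain the second, integrate $\sum_sX_{as}\,\partial f(XX^t)/\partial X_{cs}=2(XX^t\nabla f)_{ac}$ by parts, take $f=F_{cb}$, and sum over $c$.

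We write $\mathsf P\To\mathsf Q$ for a conversion. Errors add under composition. Running times refer to real arithmetic with access to standard normal draws, and polynomial time means polynomial in $n$ and the norm of the input. Discarding or linearly transforming observations gives exact conversions. So do
\begin{equation}\label{eq:exact}
\Gs_n(A)\To\Gs_{n/t^2}(tA+B),\qquad
\Gs_{n_1+n_2}(A)\To\Gs_{n_1}(A)\otimes\Gs_{n_2}(A)
\end{equation}
for known $t\ne0$ and $B$. For the last one, let $n=n_1+n_2$, draw $G'\sim\GOE(p)$, and map $Y$ to $Y+G'\sqrt{n_2/(nn_1)}$ and $Y-G'\sqrt{n_1/(nn_2)}$. In particular we can always decrease $n$, and we round sample sizes down without comment.

Throughout Sections \ref{sec:hermite}--\ref{sec:precision}, $n$ and $k$ are integers and
\begin{equation}\label{eq:standing}
C_0(p/n)^{1/3}\le\eta\le\tfrac12,\qquad |2k-n|\le3p,
\end{equation}
where $C_0$ is a sufficiently large absolute constant. We set
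\[
\Delta=\frac{\eta^2\sqrt n}{400},\qquad x_j=2\sqrt{2k}+j\Delta\quad(j=1,\dots,6).
\]
Since $\eta^3n\ge C_0^3p$, we have
\begin{equation}\label{eq:scales}
|\sqrt{2k}-\sqrt n|\le\Delta,\qquad \Delta^3\sqrt n\ge1.
\end{equation}
A quantity is called \emph{negligible} if it is at most $n^Ce^{-c\eta^3n}$.

\section{The truncated Hermite function}\label{sec:hermite}

The eigenvalues of a $k\times k$ Gaussian symplectic matrix have density proportional to
\[
w(h)=e^{-|h|^2/2}\prod_{j<l}(h_l-h_j)^4,\qquad h_1<\dots<h_k.
\]
Let $\Pi(M,h)=\prod_{j=1}^k\det(M-h_j)$. By the duality mentioned in the introduction, the average of $\Pi(M,h)$ over $h$ is a Hermite polynomial of matrix argument, whose convolution with the GOE is $\det M^k$. This polynomial changes sign. We will not need the duality itself, and work instead with the following modification.

\begin{definition}[Truncated Hermite function]
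Let $\Omega=\{h_1<\dots<h_k<x_2\}$. For $M\succ x_3$, define
\[
H(M)=\int_\Omega w(h)\,\Pi(M,h)\,dh>0.
\]
We write $\langle\cdot\rangle_M$ for expectation under the density $w\Pi/H(M)$ on $\Omega$, and $\beta(M)$ for the marginal density of $h_k$ at the endpoint $x_2$.
\end{definition}

The effect of the truncation is measured by $\beta$, which is small.

\begin{lemma}\label{lem:wall}
For all $M\succ x_3$ we have $\beta(M)\le Ce^{-c\eta^3n}/\Delta\le1/\Delta$.
\end{lemma}
\begin{proof}
Let $\Phi$ be the distribution function of $h_k$ under the untruncated density proportional to $w$. On $\Omega$, the function $\Pi(M,\cdot)$ is positive and decreasing in every coordinate. By Lemma \ref{lem:holley}, weighting by it makes $h$ stochastically smaller. Hence $h_k>x_2-t$ has weighted probability at most $1-\Phi(x_2-t)/\Phi(x_2)$. Dividing by $t$ and letting $t\downarrow0$ gives $\beta(M)\le(\log\Phi)'(x_2)$.

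The density $w$ is log-concave, so $\log\Phi$ is concave by Pr\'ekopa's theorem. Therefore $(\log\Phi)'(x_2)\le-\log\Phi(x_1)/\Delta$. Finally, Lemma \ref{lem:LR} gives $1-\Phi(x_1)\le Ce^{-c\eta^3n}$, and $\eta^3n\ge C_0^3$ is large.
\end{proof}

Define the matrix-valued Hermite operator by
\[
\mathcal Lf=2\,\nabla\cdot\nabla f-M\nabla f+kfI.
\]

\begin{proposition}\label{prop:hermite}
For $M\succ x_3$ we have $\mathcal LH(M)=\beta(M)H(M)(M-x_2)^{-1}$.
\end{proposition}
\begin{proof}
Let $r_j=(M-h_j)^{-1}$. By \eqref{eq:resolvent}, $\nabla\Pi=\Pi\sum_jr_j$ and
\[
2\,\nabla\cdot\nabla\Pi=\Pi\Big[2\sum_{j\ne l}r_jr_l+\sum_j(r_j^2-r_j\tr r_j)\Big].
\]
Differentiating in $h$ instead gives
\[
\sum_j\frac{\partial}{\partial h_j}(w\Pi r_j)
=w\Pi\sum_j\Big[r_j^2-r_j\tr r_j-h_jr_j+\sum_{l\ne j}\frac{4r_j}{h_j-h_l}\Big].
\]
Now $-h_jr_j=I-Mr_j$ and $r_j-r_l=(h_j-h_l)r_jr_l$. After symmetrizing the double sum, the right side equals $w\,\mathcal L\Pi$. Integrate over $\Omega$ and apply the divergence theorem. The faces $h_j=h_{j+1}$ contribute nothing because $w$ vanishes there. The face $h_k=x_2$ contributes the stated term.
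\end{proof}

The function $H$ depends only on the eigenvalues $m_1,\dots,m_p$ of $M$. The next lemma bounds from below the force with which it pushes the small eigenvalues upward. This is where the exponent $1/3$ arises.

\begin{lemma}\label{lem:force}
If $M\succ x_3$ and $m_i\le x_5$, then
\[
\frac{\partial}{\partial m_i}\log H\ge\frac{x_5}4-\frac{3}{20}\eta\sqrt n.
\]
\end{lemma}
\begin{proof}
Fix $M$. For $x>x_2$, put $s(x)=\sum_j(x-h_j)^{-1}$ and $\sigma(x)=\sum_j(x-h_j)^{-2}$. The derivative in question is $\langle s(m_i)\rangle_M\ge\langle s(x_5)\rangle_M$. So it suffices to show that
\[
d(x)=\frac x4-\langle s(x)\rangle_M
\]
satisfies $d(x_5)\le\frac3{20}\eta\sqrt n$. Note that $d'=\frac14+\langle\sigma\rangle_M>0$.

Apply the divergence theorem as before, now to the vector field with components $w\Pi/(x-h_j)$. This yields
\[
\big\langle2s^2-xs+k\big\rangle_M
=\Big\langle\sigma+\sum_j\frac{\tr r_j}{x-h_j}\Big\rangle_M+\frac{\beta(M)}{x-x_2}.
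\]
Let $x\in[x_5,x_6]$. Since $h_j<x_2$ and $M\succ x_3$, we have $\tr r_j\le4p/(x-h_j)$. By Lemma \ref{lem:wall} and \eqref{eq:scales}, the right side is at most
\[
5p\,d'(x)+\Delta^{-2}\le5p\,d'(x)+\Delta\sqrt n.
\]
By Jensen's inequality, the left side is at least $2d^2-(x^2-8k)/8\ge2d^2-4\Delta\sqrt n$. Thus
\[
5p\,d'\ge2d^2-5\Delta\sqrt n\qquad\text{on }[x_5,x_6].
\]
Suppose that $d(x_5)>\frac3{20}\eta\sqrt n$. Then $d^2>9\Delta\sqrt n$ on this interval, so $d'\ge d^2/(5p)$. Integrating $d'/d^2$ gives $1/d(x_5)\ge\Delta/(5p)$, that is, $5p\ge3\eta^3n/8000$. This contradicts \eqref{eq:standing}.
\end{proof}

\section{The remainder distributions}\label{sec:remainder}

We now use $H$ to build two families of distributions, one for each direction of the conversion.

\begin{definition}[Remainder distributions]\label{def:remainder}
Let $u$ be a symmetric matrix, in one of the following two cases.
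\begin{enumerate}
\item[(a)] $u\succeq(1+\eta)\sqrt n$. Choose $n'\in\{n,n+1\}$ even, and put $k=n'/2$ and $V(M)=\frac14\tr(M-u)^2$.
\item[(b)] $0\prec u\preceq(1-\eta)\sqrt n$. Choose $n'\in\{n-1,n\}$ with $n'-p-1$ even, and put $k=(n'-p-1)/2$ and $V(M)=\frac12\tr(uM)$.
\end{enumerate}
The remainder distribution $\nu_u$ has density proportional to $e^{-V(M)}H(M)$ on $\{M\succ x_3\}$.
\end{definition}

In both cases $|2k-n|\le3p$, as \eqref{eq:standing} requires. The goal of this section is the following.

\begin{theorem}[Approximate factorizations]\label{thm:factor}
Let $M\sim\nu_u$, $W\sim\Wi_p(n',u^{-1})$ and $Y\sim\Gs_1(u)$ be independent. Then
\begin{align*}
\TV(M-W,\,Y)&\le n^Ce^{-c\eta^3n}&&\text{in case (a)},\\
\TV(M-Y,\,W)&\le n^Ce^{-c\eta^3n}\,(1+\|u^{-1}\|)&&\text{in case (b)}.
\end{align*}
\end{theorem}

For example, take $u=(1+\eta)\sqrt n\,I$. Then a GOE matrix is nearly a sum of two independent terms, one of which is a centered Wishart matrix carrying a fraction of about $(1+\eta)^{-2}$ of the variance. This remains true when $p^3\gg n$, although that term is then asymptotically singular with respect to the GOE of the same variance.

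We first show that $\nu_u$ keeps away from the boundary of its support.

\begin{lemma}\label{lem:gap}
In both cases, $\nu_u(\lambda_{\min}(M)\le x_4)\le Ce^{-c\eta^3n}\le\frac12$.
\end{lemma}
\begin{proof}
The ordered eigenvalues have density proportional to $\Psi(m)\prod_{i<l}(m_l-m_i)$ on $\{x_3<m_1<\dots<m_p\}$, where
\[
\Psi(m)=H(\operatorname{diag}m)\int e^{-V(O\operatorname{diag}(m)O^t)}\,dO
\]
and $dO$ is Haar measure on the orthogonal group. Let $o_i$ be the $i$th column of $O$, and suppose that $m_i\le x_5$. The derivative of $-V$ with respect to $m_i$ is
\begin{align*}
\tfrac12(o_i^tuo_i-m_i)&\ge\tfrac12(1+\eta)\sqrt n-\tfrac12x_5&&\text{in case (a)},\\
-\tfrac12o_i^tuo_i&\ge-\tfrac12(1-\eta)\sqrt n&&\text{in case (b)}.
\end{align*}
By \eqref{eq:scales}, $|x_5/4-\sqrt n/2|\le2\Delta\le\eta\sqrt n/400$. Adding the bound of Lemma \ref{lem:force}, we obtain in both cases
\[
\frac{\partial}{\partial m_i}\log\Psi(m)\ge\lambda:=\frac{\eta\sqrt n}4
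\qquad\text{whenever }m\in(x_3,\infty)^p\text{ and }m_i\le x_5.
\]

Compare $m$ with a vector $m'$ whose density is proportional to $e^{\lambda\sum m_i'}\prod_{i<l}(m_l'-m_i')$ on $\{m_1'<\dots<m_p'<x_5\}$. For $m$ and $m'$ in the two supports, the last display gives
\[
\Psi(m\vee m')\,e^{\lambda\sum(m_i\wedge m_i')}\ge\Psi(m)\,e^{\lambda\sum m_i'}.
\]
By Lemma \ref{lem:holley}, $m$ stochastically dominates $m'$. But the numbers $2\lambda(x_5-m_i')$ are distributed as the eigenvalues of a $\Wi_p(p+1,I)$ matrix. So the probability in the lemma is at most the probability that such a matrix has norm at least $2\lambda\Delta=\eta^3n/800$. Since $\eta^3n\ge C_0^3p$, the singular value bound of Section \ref{sec:notation} finishes the proof.
\end{proof}

We can therefore replace the sharp boundary by a smooth one. Let $\phi:\R\to[0,1]$ be smooth, equal to $0$ below $x_3$ and to $1$ above $x_4$, with $|\phi'|\le C/\Delta$ and $|\phi''|\le C/\Delta^2$. Put
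\[
\chi(M)=\det\phi(M),\qquad \widehat H=\chi H,\qquad \mathcal E=\mathcal L\widehat H.
\]
Extended by zero, $\widehat H$ is smooth on all symmetric matrices. Let $\widehat\nu_u$ have density proportional to $e^{-V}\widehat H$.

\begin{lemma}\label{lem:cutoff}
In both cases, the quantities
\[
\TV(\nu_u,\widehat\nu_u)\qquad\text{and}\qquad
\delta:=\frac{\int\|\mathcal E\|_F\,e^{-V}dM}{\int\widehat H\,e^{-V}dM}
\]
are negligible.
\end{lemma}
\begin{proof}
Since $0\le\chi\le1$ and $\chi=1$ on $\{M\succ x_4\}$, the first claim follows from Lemma \ref{lem:gap}. That lemma also shows that the denominator of $\delta$ is at least $\frac12\int_{M\succ x_3}He^{-V}$. Next,
\[
\mathcal E=\chi\,\mathcal LH+H\,(2\,\nabla\cdot\nabla\chi-M\nabla\chi)+2(\nabla\chi\,\nabla H+\nabla H\,\nabla\chi).
\]
Write $\chi_i=\partial\chi/\partial m_i$. In an eigenbasis of $M$, the matrices $\nabla\chi$ and $\nabla\cdot\nabla\chi$ are diagonal, with entries
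\[
\chi_i\qquad\text{and}\qquad\frac{\partial\chi_i}{\partial m_i}+\frac12\sum_{l\ne i}\frac{\chi_i-\chi_l}{m_i-m_l}.
\]
Hence $\|\nabla\chi\|\le C/\Delta$ and $\|\nabla\cdot\nabla\chi\|\le Cp/\Delta^2$. As $\chi_i$ vanishes unless $m_i\in[x_3,x_4]$, we also have $\|M\nabla\chi\|\le Cx_4/\Delta$. All three matrices vanish when $M\succ x_4$. Moreover, $\|\nabla H\|\le kH/\Delta$. Together with Proposition \ref{prop:hermite}, Lemma \ref{lem:wall} and \eqref{eq:scales}, this gives
\[
\|\mathcal E(M)\|_F\le n^CH(M)\big(e^{-c\eta^3n}+\mathbf 1[\lambda_{\min}(M)\le x_4]\big)\qquad\text{for }M\succ x_3.
\]
Elsewhere $\mathcal E=0$. Integrate and apply Lemma \ref{lem:gap} once more.
\end{proof}

The Hermite equation is of second order, but after either convolution it becomes a first-order equation for a likelihood ratio. An isoperimetric inequality then shows that this ratio is nearly constant.

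\begin{proof}[Proof of Theorem \ref{thm:factor}]
By Lemma \ref{lem:cutoff}, we may assume that $M\sim\widehat\nu_u$.

\emph{Case (a).} Put $\rho(M)=e^{-\tr M^2/4}\widehat H(M)$ and
\[
J=2\nabla\rho+M\rho=2e^{-\tr M^2/4}\,\nabla\widehat H,
\qquad\text{so that}\qquad
\nabla\cdot J+k\rho I=e^{-\tr M^2/4}\,\mathcal E.
\]
Write $W=XX^t$ with $X\in\R^{p\times2k}$. The density of $M-W$ at a point $Y$ is $Z^{-1}e^{\tr(uY)/2}q(Y)$, where
\[
q(Y)=\int\rho(Y+XX^t)\,dX,\qquad
Z=\int\rho(M)e^{\tr(uM)/2}dM\int e^{-\tr(uXX^t)/2}dX.
\]
With $M=Y+W$ inside the integrals, the second identity in \eqref{eq:ibp} gives
\[
2\nabla q+Yq=\int(J-W\rho)\,dX
=-\frac1k\int W(\nabla\cdot J+k\rho I)\,dX
=-\frac1k\int W\,\mathcal E\,e^{-\tr M^2/4}\,dX.
\]
Let $\gamma$ be the density of $\Gs_1(u)$, and let $L$ be the likelihood ratio of $M-W$ with respect to it. Then $\gamma\nabla L=(2Z)^{-1}e^{\tr(uY)/2}(2\nabla q+Yq)$. Taking norms, integrating in $Y$ and changing variables back to $M$, we find
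\[
\int\|\nabla L\|_F\,\gamma\le\frac{\E\|W\|}{2k}\,\delta\le\delta\tr u^{-1}\le n\delta.
\]
By Lemma \ref{lem:cheeger}, $\int|L-1|\,\gamma\le Cpn\delta$, which is negligible.

\emph{Case (b).} Put $g(W)=\E\widehat H(W+G)$ with $G\sim\GOE(p)$. The density of $M-Y$ at a point $W$ is $q(W)=Z^{-1}e^{-\tr(uW)/2}g(W)$, where $Z$ normalizes. The first identity in \eqref{eq:ibp}, applied to $F(G)=\nabla\widehat H(W+G)$, gives
\[
\E\,\mathcal E(W+G)=kg(W)I-W\nabla g(W).
\]
The Wishart density $f$ is proportional to $\det W^ke^{-\tr(uW)/2}$. Hence $L=q/f$ satisfies
\[
f\,\nabla L=-Z^{-1}e^{-\tr(uW)/2}\,W^{-1}\E\,\mathcal E(W+G)\qquad\text{for }W\succ0.
\]
Let $\mathcal K=\{W\succeq I\}$. On this set $\|W^{-1}\|\le1$. The substitution $M=W+G$, made both in the integral and in $Z$, shows that $\int_{\mathcal K}\|\nabla L\|_F\,f\le\delta$.

Both $f$ and $q$ give $\mathcal K$ mass at least $1-Ce^{-cn}$. For $f$, this follows from the singular value bound and $u\preceq\sqrt n$. For $q$, it follows from $M-Y\succeq x_3-\sqrt n-\|G\|$ and $x_3\ge2\sqrt n$. The normalized restriction of $f$ to $\mathcal K$ is log-concave, with root mean square norm at most $n^C\|u^{-1}\|$. By Lemma \ref{lem:cheeger},
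\[
\int_{\mathcal K}\Big|L-\frac{q(\mathcal K)}{f(\mathcal K)}\Big|\,f\le n^C\|u^{-1}\|\,\delta.
\]
Together with the two mass bounds, this proves the claim.
\end{proof}

\section{Wishart equivalence: the precision point-of-view}\label{sec:precision}

The natural parameter of a centered normal sample is its precision matrix $\Theta$. In a direction $B$, the Fisher information of $\Ss_n(\Theta^{-1})$ is $\frac n2\tr(\Theta^{-1}B\Theta^{-1}B)$, and that of $\Gs_n(\Theta)$ is $\frac n2\tr B^2$. So the Gaussian matrix has more Fisher information when $\Theta\succ I$, and the sample has more when $\Theta\prec I$. With a margin of $\eta$, this infinitesimal comparison extends to the entire experiments.

\begin{theorem}\label{thm:precision}
Let $C_0(p/n)^{1/3}\le\eta\le\frac12$. There are polynomial-time conversions
\begin{enumerate}
\item[(a)] $\Gs_n(\Theta)\To\Ss_n(\Theta^{-1})$, with error at most $n^Ce^{-c\eta^3n}$ for all $\Theta\succeq1+\eta$;
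\item[(b)] $\Ss_n(\Theta^{-1})\To\Gs_n(\Theta)$, with error at most $n^Ce^{-c\eta^3n}\|\Theta^{-1}\|$ for all $0\prec\Theta\preceq1-\eta$.
\end{enumerate}
\end{theorem}
\begin{proof}
Put $u=\sqrt n\,\Theta$ and choose $n',k$ as in Definition \ref{def:remainder}. The experiment $\Gs_n(\Theta)$ is a rescaling of $\Gs_1(u)$. A sample of size $n'$ can be rescaled to a matrix $X$ with $\mathrm N(0,u^{-1})$ columns, and then $W=XX^t\sim\Wi_p(n',u^{-1})$. Conversely, $W^{1/2}O$ has the law of $X$ when $O$ is a uniform $p\times n'$ matrix with orthonormal rows. Discarding at most one observation, it remains to convert between $Y\sim\Gs_1(u)$ and $W$.

\emph{Case (a).} Given $Y$, draw $(M,h)$ from the density proportional to
\begin{equation}\label{eq:kernel-a}
\det(M-Y)^{(n'-p-1)/2}\,e^{-\tr M^2/4}\,w(h)\,\Pi(M,h),\qquad M\succ Y,\quad M\succ x_3,\quad h\in\Omega,
\end{equation}
and output $M-Y$. This rule does not involve $u$.

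To analyze it, let $M\sim\nu_u$ and $W$ be independent, and put $\widetilde Y=M-W$. The joint density of $(M,\widetilde Y)$ is proportional to
\[
e^{\tr(u\widetilde Y)/2}\,\det(M-\widetilde Y)^{(n'-p-1)/2}\,e^{-\tr M^2/4}\,H(M)
\]
on $\{M\succ\widetilde Y,\ M\succ x_3\}$. So \eqref{eq:kernel-a}, with $h$ integrated out, is the conditional law of $M$ given $\widetilde Y=Y$. On input $\widetilde Y$ the output is therefore exactly Wishart. On input $Y$ the error is at most $\TV(\widetilde Y,Y)$, which Theorem \ref{thm:factor} bounds.

\emph{Case (b).} Given $W$, draw $(M,h)$ from the density proportional to
\begin{equation}\label{eq:kernel-b}
e^{-\tr(M-W)^2/4}\,w(h)\,\Pi(M,h),\qquad M\succ x_3,\quad h\in\Omega,
\end{equation}
and output $M-W$. If $M\sim\nu_u$ and $Y$ are independent and $\widetilde W=M-Y$, the joint density of $(M,\widetilde W)$ is proportional to $e^{-\tr(u\widetilde W)/2}e^{-\tr(M-\widetilde W)^2/4}H(M)$. As before, the output is exact on input $\widetilde W$, and Theorem \ref{thm:factor} bounds the error on input $W$.

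Both \eqref{eq:kernel-a} and \eqref{eq:kernel-b} are jointly log-concave in $(M,h)$, because $\log\det$ is concave. By Lemma \ref{lem:sampling} they can be sampled in polynomial time within total variation $e^{-n}$, which does not affect the bounds.
\end{proof}

\section{Wishart equivalence: the covariance point-of-view}\label{sec:covariance}

The classical approximation adds noise to $\Sigma$ rather than to $\Sigma^{-1}$. To connect the two, we must invert a matrix observed in GOE noise while keeping the noise Gaussian. Samples allow a nonlinear operation that does this: deleting coordinates replaces the precision matrix by a Schur complement. The use of block matrices below follows the linearization idea of \cite{HT}.

\begin{proposition}\label{prop:invert}
Let $C(p/n)^{1/3}\le\eta\le c$. There is a polynomial-time conversion
\[
\Gs_n(I+A)\To\Gs_{(1-C\eta)n}\big((I+A)^{-1}\big)
\]
whose error is negligible for all $\|A\|\le\eta$.
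\end{proposition}
\begin{proof}
We have $(I+A)^{-1}=I-A+Q$ with $Q=A(I+A)^{-1}A\succeq0$. Put $t=1/(4\eta)\ge1$, $m=\lfloor\eta^3n/2\rfloor$ and
\[
P=\begin{pmatrix}I&tA\\ tA&I+A\end{pmatrix},\qquad\text{so that}\qquad\|P-I\|\le\tfrac12.
\]
A square standard normal matrix is the sum of $G/\sqrt2$ and an independent antisymmetric matrix. We can therefore assemble $\Gs_{9m}(P)$ exactly from independent copies of $\Gs_{18t^2m}(A)$ and $\Gs_{9m}(A)$. Since $18t^2m+9m\le\eta n$, the splitting in \eqref{eq:exact} provides these copies together with an independent $Y_0\sim\Gs_{(1-\eta)n}(A)$.

Rescale $\Gs_{9m}(P)$ to $\Gs_m(3P)$. Theorem \ref{thm:precision}(a), with margin $\frac12$ and dimension $2p$, converts it into $m$ samples with precision matrix $3P$. The theorem applies because $m/p$ is large. Keep the first $p$ coordinates of each sample. Their precision matrix is the Schur complement $3(I-t^2Q)$, and $\frac12\preceq I-t^2Q\preceq1$ because $P\succeq\frac12$. Rescale the samples so that their precision matrix is $\frac12(I-t^2Q)$. Theorem \ref{thm:precision}(b), with margin $\frac12$, and an affine map then produce $Y_1\sim\Gs_{t^4m/4}(Q)$, independent of $Y_0$. The total error is at most $m^Ce^{-cm}$, which is negligible.

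Output $I-Y_0+Y_1$. It equals $(I+A)^{-1}$ plus GOE noise whose off-diagonal variance is
\[
\frac1{(1-\eta)n}+\frac4{t^4m}\le\frac{1+C\eta}n.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\Theta=\Sigma^{-1}$. For $t=(1+\eta)^2$ we have $t\Theta\succeq1+\eta$, so Theorem \ref{thm:precision}(a) gives
\[
\Gs_n(\Theta)\To\Gs_{n/t^2}(t\Theta)\To\Ss_{n/t^2}(\Sigma/t)\To\Ss_{n/t^2}(\Sigma).
\]
For $t=(1-\eta)^2$ we have $t\Theta\preceq1-\eta$, so Theorem \ref{thm:precision}(b) gives
\[
\Ss_n(\Sigma)\To\Ss_n(\Sigma/t)\To\Gs_n(t\Theta)\To\Gs_{t^2n}(\Theta).
\]
Both $\Sigma$ and $\Theta$ are within $2\eta$ of $I$. So Proposition \ref{prop:invert}, with $2\eta$ in place of $\eta$, converts between the two Gaussian experiments in either direction. Each step loses a fraction $O(\eta)$ of $n$ and has negligible error. Composing them proves the theorem.
\end{proof}

For a general $\Sigma$, the usual normal approximation uses an estimated variance. Let $\widehat\Sigma$ be the sample covariance matrix of a pilot sample of size $\lceil\eta n\rceil$. Let $\mathsf N_n(\Sigma)$ be the law of the pair
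\[
\Big(\widehat\Sigma,\ \Sigma+n^{-1/2}\,\widehat\Sigma^{1/2}G\,\widehat\Sigma^{1/2}\Big),
\]
where $G\sim\GOE(p)$ is independent of $\widehat\Sigma$.

\begin{corollary}[Global equivalence]\label{cor:global}
Let $C(p/n)^{1/3}\le\eta\le c$. There are polynomial-time conversions
\[
\Ss_{(1+C\eta)n}(\Sigma)\To\mathsf N_n(\Sigma)\To\Ss_{(1-C\eta)n}(\Sigma)
\]
with error at most $n^Ce^{-c\eta^3n}$, simultaneously for all positive-definite $\Sigma$.
\end{corollary}
\begin{proof}
Let $\Sigma'=\widehat\Sigma^{-1/2}\Sigma\widehat\Sigma^{-1/2}$ and $m=\lceil\eta n\rceil$. The eigenvalues of $\Sigma'$ are the reciprocals of those of a $\Wi_p(m,I)/m$ matrix. Since $\eta\sqrt m/10\ge\sqrt p$, the singular value bound gives $\|\Sigma'-I\|\le\eta$ outside an event of probability $2e^{-c\eta^3n}$. Given $\widehat\Sigma$, whitening by $\widehat\Sigma^{-1/2}$ turns the second component of $\mathsf N_n(\Sigma)$ into $\Gs_n(\Sigma')$. It turns any further observations into a sample with covariance $\Sigma'$. Apply Theorem \ref{thm:main} conditionally, then undo the whitening.
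\end{proof}

If a constant factor in the sample size is acceptable, a bound on the spectrum can replace the pilot sample.

\begin{corollary}[Inversion of a normal sample]\label{cor:invert}
For every $\kappa\ge1$ there is $C_\kappa$ with the following property. If $n\ge C_\kappa p$, then each of $\Ss_n(\Sigma)$, $\Ss_n(\Sigma^{-1})$, $\Gs_n(\Sigma)$ and $\Gs_n(\Sigma^{-1})$ can be converted in polynomial time into each of the others, with $n$ replaced by $n/C_\kappa$. The error is at most $e^{-n/C_\kappa}$ for all $\kappa^{-1}\preceq\Sigma\preceq\kappa$.
\end{corollary}
\begin{proof}
After rescaling, Theorem \ref{thm:precision} with margin $\frac12$ converts between $\Gs(P)$ and $\Ss(P^{-1})$ whenever the spectrum of $P$ lies in a known compact subset of $(0,\infty)$. The loss is a constant factor in $n$. Take $P=\Sigma$ and $P=\Sigma^{-1}$. By symmetry, it remains to convert $\Gs(\Sigma)$ into $\Gs(\Sigma^{-1})$. From $\Gs_n(\Sigma)$ we can assemble $\Gs_n(P)$ for
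\[
P=\begin{pmatrix}(\kappa+1)I&I\\ I&\Sigma\end{pmatrix}.
\]
The spectrum of this matrix is bounded above and away from zero in terms of $\kappa$. Convert to samples, keep the first $p$ coordinates, and convert back. The result is an observation of $(\kappa+1)I-\Sigma^{-1}$ in GOE noise.
\end{proof}

\section{The effect on spiked models}\label{sec:spiked}

The spiked covariance and spiked Wigner models are usually analyzed separately, and their thresholds are then found to agree. Theorem \ref{thm:main} shows that in the middle-scale regimes they must agree.

\begin{corollary}\label{cor:spiked}
Let $p/n\to0$ and $\theta_n\to0$. There is a sequence $\varepsilon_n\to0$ such that the following conversions exist, in polynomial time and with error tending to zero uniformly over symmetric $A$ with $\|A\|\le\theta_n$:
\[
(1+\varepsilon_n)\sqrt n\,A+\GOE(p)\ \To\ \mathrm N_p(0,I+A)^{\otimes n}\ \To\ (1-\varepsilon_n)\sqrt n\,A+\GOE(p).
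\]
\end{corollary}
\begin{proof}
The experiment $\Gs_m(I+A)$ is an affine image of $\sqrt m\,A+G$. Apply Theorem \ref{thm:main} with $\eta=\max\{\theta_n,\,C(p/n)^{1/3},\,n^{-1/4}\}$.
\end{proof}

The bound on $A$ accommodates every fixed multiple of the spectral threshold $\sqrt{p/n}$. Since one map serves all $A$, including $A=0$, the corollary applies to detection and to recovery, under any prior. Sharp thresholds in the signal strength, whether statistical or computational, therefore transfer with their constants.

As an example, consider sparse principal component analysis. Here one tests $\mathrm N_d(0,I)^{\otimes n}$ against $\mathrm N_d(0,I+\theta vv^t)^{\otimes n}$, where $v=\mathbf 1_T/\sqrt\ell$ for a uniformly random set $T$ of size $\ell$. For $\theta>0$, tight lower bounds from planted clique are due to \cite{BB19}. For $\theta<0$, the lower bound of \cite{BB20} requires $\ell=o(n^{1/6})$, because of the cubic condition. That restriction can now be removed.

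\begin{corollary}\label{cor:clique}
Let $\ell\to\infty$, let $n$ and $d$ be polynomial in $\ell$, and suppose that $\ell^2=o(\min(n,d))$. Let $\theta$ have either sign, with $|\theta|=o(\ell/\sqrt{n\log\ell})$. Then a polynomial-time test for this problem with vanishing error gives such a test for a planted clique of size $\ell=o(\sqrt N)$ in $G(N,\frac12)$.
\end{corollary}
\begin{proof}
Choose $N$ with $\ell^2\ll N\ll\min(n,d)$, and put $\mu=|\theta|\sqrt n/\ell=o(1/\sqrt{\log N})$. Brennan, Bresler and Huleihel \cite{BBH} give a polynomial-time map with the following behavior, up to total variation $o(1)$. It sends $G(N,\frac12)$ to a $p\times p$ standard normal matrix $Z$, where $p=O(N)$. It sends the planted graph to $\mu\mathbf 1_T\mathbf 1_T^t+Z$ with $T$ uniform of size $\ell$.

Symmetrizing and applying an affine map, with a change of sign if $\theta<0$, gives $\Gs_{2n}(I)$ or $\Gs_{2n}(I+\theta vv^t)$. Theorem \ref{thm:main}, with a small constant $\eta$, converts this into $n$ samples. Append $d-p$ standard normal coordinates to each sample, and apply one random permutation to the coordinates.
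\end{proof}

\section{The cost of normality}\label{sec:cost}

We now prove Theorem \ref{thm:lower}. Give the parameter a Gaussian prior. If the sample were simulated from a Gaussian observation, every estimation error would be a GOE matrix plus an independent remainder. For a real sample, the first four moments of a suitable estimation error force that remainder to be more skewed than its size allows.

\begin{proof}[Proof of Theorem \ref{thm:lower}]
Write $y=p/n$ and $\tau=p^{-1}\tr$. Let $a\sim\GOE(p)/\sqrt p$. For the first statement, put $\Sigma=I+\sqrt y\,a$ and $\iota=0$. For the second, put $\Sigma^{-1}=I-\sqrt y\,a$ and $\iota=1$. With probability tending to one, $\|a\|\le\frac52$, and then $\|\Sigma-I\|\le3\sqrt y$. For a sample with sample covariance matrix $S$, define
\[
D=a-\frac{S-I}{2\sqrt y}+\frac{\iota\sqrt y}2.
\]
Choose $\omega\to\infty$ with $\omega/p=o(y^{2/3})$, which is possible because $p^5/n^2\to\infty$. Let $\xi=C_1y+\omega/p$ for a large absolute constant $C_1$. Let $\mathcal A$ be the event that $\|D\|\le4$ and that
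\begin{equation}\label{eq:moments}
\tau D=0,\qquad\tau D^2=\frac12,\qquad\tau D^3=\frac{2-3\iota}8\sqrt y,\qquad\tau D^4=\frac12
\end{equation}
all hold with error at most $\xi$. It suffices to show that $\Prob(\mathcal A)\to1$ for a real sample and $\Prob(\mathcal A)\to0$ for a simulated one.

\emph{A real sample.} Here $S=\Sigma^{1/2}(I+\sqrt y\,s)\Sigma^{1/2}$, where $s=(XX^t-n)/\sqrt{np}$ and $X$ is an independent $p\times n$ standard normal matrix. With probability tending to one, $\|s\|\le3$. A Taylor expansion in operator norm gives $D=D_0+\sqrt y\,D_1+O(y)$, where
\[
D_0=\frac{a-s}2,\qquad D_1=-\frac{as+sa}4-\frac\iota2(a^2-1).
\]
By Lemma \ref{lem:free}, up to $O_P(1/p)$ we may compute traces as if $a$ were a standard semicircular variable free from $s$, with the first four moments of $s$ equal to $0,1,\sqrt y,2+y$. This gives
\begin{gather*}
\tau D_0=\tau D_1=0,\qquad\tau D_0^2=\tfrac12,\qquad\tau D_0^3=-\tfrac18\sqrt y,\qquad\tau D_0^4=\tfrac12+\tfrac y{16},\\
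\tau(D_0^2D_1)=\tfrac18(1-\iota).
\end{gather*}
The last value follows from $\tau[(a-s)^2(as+sa)]=-2$ and $\tau[(a-s)^2(a^2-1)]=1$. The traces $\tau(D_0D_1)$ and $\tau(D_0^3D_1)$ involve only words of odd length, and are $O(\sqrt y)$. Hence \eqref{eq:moments} holds with error $O(y)+O_P(1/p)$, and $\Prob(\mathcal A)\to1$.

\emph{A simulated sample.} The Gaussian observation is an affine function of $B=a+G/\sqrt{(1+\eta)p}$. By Gaussian conditioning, $a=\E[a\mid B]+\sqrt t\,g$, where $t=1/(2+\eta)$ and $g\sim\GOE(p)/\sqrt p$ is independent of $B$. The simulated $S$ depends only on $B$ and the randomness of the kernel. Therefore $D=\sqrt t\,g+R$, with $R$ independent of $g$.

On $\mathcal A\cap\{\|g\|\le3\}$ we have $\|R\|\le7$. Apply Lemma \ref{lem:free} conditionally on $R$. On $\mathcal A$, outside an event of vanishing probability, the identities
\begin{gather*}
\tau D=\tau R,\qquad\tau D^2=\tau R^2+t,\qquad\tau D^3=\tau R^3+3t\,\tau R,\\
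\tau D^4=\tau R^4+4t\,\tau R^2+2t(\tau R)^2+2t^2
\end{gather*}
hold with error at most $\xi$. Put $v=\frac12-t\in[0,\eta/4]$. Comparing with \eqref{eq:moments}, we get $\tau R=O(\xi)$, $\tau R^2=v+O(\xi)$, and
\[
|\tau R^3|\ge\tfrac18\sqrt y-C\xi,\qquad
\tau R^4=2(t+v)^2-4tv-2t^2+O(\xi)=2v^2+O(\xi).
\]
H\"older's inequality $|\tau R^3|\le(\tau R^4)^{3/4}$ now requires
\[
\tfrac18\sqrt y\le C\xi+(\eta^2+C\xi)^{3/4}.
\]
But $\eta^2\le c^2y^{2/3}$ and $\xi\le(C_1c^{1/3}+o(1))y^{2/3}$, where $c$ is the constant in the theorem. For small enough $c$ and large $n$ the inequality is false. Thus $\Prob(\mathcal A)\to0$.
\end{proof}

\section{Auxiliary results}\label{sec:aux}

Here we state the known results used above and verify their hypotheses where necessary.

\begin{lemma}[Holley--Preston inequality \cite{Pr}]\label{lem:holley}
Let $f,g$ be probability densities on $\R^m$ such that $f(x\vee y)\,g(x\wedge y)\ge f(x)\,g(y)$ for all $x,y$, where $\vee$ and $\wedge$ act coordinatewise. Then $f$ stochastically dominates $g$.

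For densities on $\{x_1<\dots<x_m\}$, a common factor $\prod_{i<l}(x_l-x_i)^b$ with $b\ge0$ may be ignored in checking the hypothesis. So may a common product of one-variable factors.
\end{lemma}

To see the last part, note that for $x_i<x_l$ and $y_i<y_l$,
\[
(x_l\vee y_l-x_i\vee y_i)(x_l\wedge y_l-x_i\wedge y_i)\ge(x_l-x_i)(y_l-y_i).
\]
Indeed, the two factors on the left have the same sum as those on the right, and lie between them.

\begin{lemma}[Ledoux and Rider {\cite[Theorem 1]{LR}}]\label{lem:LR}
If $h$ has density proportional to $w$, then for $0<\varepsilon\le1$,
\[
\Prob\big(h_k\ge2\sqrt{2k}\,(1+\varepsilon)\big)\le Ce^{-ck\varepsilon^{3/2}}.
\]
\end{lemma}

\begin{lemma}[Kannan, Lov\'asz and Simonovits \cite{KLS}; Bobkov \cite{Bob}]\label{lem:cheeger}
If $Z$ has a log-concave density on a Euclidean space, then for locally Lipschitz integrable $L$,
\[
\E|L(Z)-\E L(Z)|\le C\,\big(\E|Z-\E Z|^2\big)^{1/2}\,\E|\nabla L(Z)|.
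\]
\end{lemma}

\begin{lemma}\label{lem:sampling}
The densities \eqref{eq:kernel-a} and \eqref{eq:kernel-b} can be sampled within total variation $\varepsilon$ in time polynomial in $n$, $\log(1/\varepsilon)$ and the norm $r$ of the input matrix.
\end{lemma}
\begin{proof}
Write either expression as $e^{-U(z)}$ with $z=(M,h)$. The function $U$ is convex, and both its value and membership in its domain can be computed in polynomial time. Let $B=(n+r)^C$. The quadratic terms dominate the logarithms, so $U(z)\ge|z|^2/C-B$. The ball of radius $\frac14$ around the point
\[
M=(x_3+r+1)I,\qquad h_j=x_2-(k+1-j)
\]
lies in the domain, and $U\le B$ on it. By convexity, the density is within a factor $e$ of its maximum on some ball of radius $B^{-C}$, which convex optimization can locate. Its second moment is at most $B^C$. Under these bounds, the rounding and hit-and-run algorithms of Lov\'asz and Vempala \cite{LV} sample a log-concave density in time polynomial in the dimension, $B$ and $\log(1/\varepsilon)$.
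\end{proof}

\begin{lemma}\label{lem:free}
Let $g\sim\GOE(p)/\sqrt p$, and let $R$ be a fixed symmetric matrix with $\|R\|\le7$. The normalized trace of any fixed word in $g$ and $R$ equals its value for a standard semicircular variable free from $R$, up to $O_P(1/p)$ uniformly in $R$. Moreover, for $y=p/n\le1$ and $s$ as in Section \ref{sec:cost},
\[
(\tau s,\ \tau s^2,\ \tau s^3,\ \tau s^4)=(0,\ 1,\ \sqrt y,\ 2+y)+O_P(1/p).
\]
\end{lemma}
\begin{proof}
For each of these traces, the gradient in the underlying standard normal variables has mean square $O(p^{-2})$. This follows from the norm bounds of Section \ref{sec:notation}, together with $\|ds\|_F\le2\|X\|\,\|dX\|_F/\sqrt{np}$. By the Gaussian Poincar\'e inequality the variances are $O(p^{-2})$.

It remains to compute the means by Wick's formula. For words in $g$ and $R$, the planar pairings give the free value and every other pairing contributes $O(1/p)$; see \cite[Section 5.4]{AGZ}. For $T=XX^t-n$ we have $\E\tr T=0$ and
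\begin{gather*}
\E\tr T^2=np(p+1),\qquad \E\tr T^3=np(p^2+3p+4),\\
\E\tr T^4=n^2p(2p^2+5p+5)+np(p^3+6p^2+21p+20).
\end{gather*}
Dividing $\E\tr T^j$ by $p(np)^{j/2}$ gives the claim.
\end{proof}

\section{Conclusion}\label{sec:conclusion}

We have shown that normal samples and Gaussian matrices are interchangeable for inference in every middle-scale regime. Several questions remain.

\begin{enumerate}
\item[(1)] What is the best margin in Theorem \ref{thm:precision} when $p/n\to y>0$? We have not optimized constants. A formal computation with free cumulants suggests that convolution factorizations exist for $\Theta\succ(1+y^{1/3})^{3/2}$ in case (a), and for $\Theta\prec(1-y^{1/3})^{3/2}$ in case (b). We have not proved this.
\item[(2)] Theorem \ref{thm:lower} concerns conversions from the Gaussian matrix to the sample, and requires $p\gg n^{2/5}$. What is the cost for smaller $p$? Is it the same in the opposite direction?
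\item[(3)] For which structured sets of covariance matrices does a constant-factor equivalence hold when $p\gg n$?
\item[(4)] Can the log-concave sampling step be replaced by a few matrix decompositions?
\item[(5)] Which other matrix exponential families are approximate convolution factors of one another? The matrix beta and matrix Langevin laws are natural places to begin.
\end{enumerate}

\end{document}
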